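\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=0.9in]{geometry}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fQ}{\mathfrak Q}
\newcommand{\fm}{\mathfrak m}
\newcommand{\sH}{\mathsf H}
\newcommand{\sV}{\mathsf V}
\newcommand{\sP}{\mathsf P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}

\title{Derived Hecke action and the motivic cohomology of\\ conjugate self-dual cusp forms}
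\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Venkatesh's conjecture that the derived Hecke action is motivic, for conjugate self-dual cusp forms of regular weight on $\GL_n$ over a CM field whose Galois representation is strongly irreducible. We construct $l_0$ higher Chow cycles on the adjoint motive, and show that derived Hecke operators are the Frobenius traces of their regulators. The rank, the level and the defect $l_0$ are arbitrary. Without any self-duality, we show that these operators lie in an exterior algebra that is defined over a number field and independent of $p$.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $F$ be a number field. The arithmetic manifolds of $\GL_1$ over $F$ are unions of tori, and their rational cohomology is free over $\bigwedge^*\Hom(\mathcal O_F^\times,\Q)$. If $p^m$ divides $\mathrm N\fq-1$, the power residue symbol at the prime $\fq$ is a class of degree one modulo $p^m$. Its value on a unit is the value of the Kummer cocycle of that unit on Frobenius.

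Venkatesh \cite{Ve} conjectured that this picture persists for cohomological cusp forms $\pi$. Residue symbols become \emph{derived Hecke operators}, Kummer classes become the Selmer group $H^1_f(F,\ad\rho_\pi(1))$, and units become the motivic cohomology of the adjoint motive. Under Taylor--Wiles hypotheses, he assembled the derived Hecke operators into an action of the exterior algebra on the dual of this Selmer group. His main conjecture is that \emph{the functionals which are rational on motivic classes preserve rational cohomology}. Khare and Ronchetti \cite{KR} constructed a version of the action at $p$. They conjectured the same rationality and verified it for tori.

The $p$-adic part of this program is well developed \cite{GV,HT,TU,Mol}, but its methods do not produce motivic classes. Rationality is proved in the literature for tori and for the trivial representation \cite{Ve,Sa}. Its weight one analogue \cite{HV} is proved for dihedral forms \cite{DHRV,Zh}. The motives in these cases are of Artin--Tate type. We prove the conjecture for a large class of cusp forms with non-abelian motives.

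\subsection*{Main results}

Let $F\subset\overline\Q$ be totally imaginary of degree $2d$, and let $n\ge2$. Let $\pi$ be a cohomological cuspidal representation of $\GL_n(\mathbb A_F)$ of \emph{regular weight}: the highest weight of its coefficient system is strictly dominant. The multiplicity space $\sH$ of $\pi_f$ in Betti cohomology is a graded vector space over a number field $E$, and
\[
\dim\sH^{q_0+i}=\binom{l_0}{i},\qquad q_0=\tfrac12dn(n-1),\qquad l_0=dn-1 .
\]
Let $\lambda\mid p$ be a place of $E$. A \emph{Taylor--Wiles sequence} $Q=(\fQ_i)$ is a sequence of places of $\overline\Q$, above primes $\fq_i$ of $F$, such that $\mathrm N\fq_i\to1$ in $\mathbb Z_p$. It has a limiting Frobenius $\sigma_Q\in G_{F(\mu_{p^\infty})}$. It also has a limiting derived Hecke operator $T'_Q:\sH\otimes E_\lambda\to\sH\otimes E_\lambda(1)$ of degree one, defined in \S\ref{s:dh}.

\begin{thmA}[Rationality]
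There is an $E$-vector space $\sV$ of degree one endomorphisms of $\sH$ with the following properties.
\begin{enumerate}
\item $\sH$ is free of rank one over $\bigwedge^*\sV$, and $\sV\otimes\C$ is the archimedean action of Prasanna--Venkatesh \cite{PV}.
\item For every $\lambda$ and every Taylor--Wiles sequence $Q$, we have $T'_Q\in\sV\otimes E_\lambda(1)$.
\end{enumerate}
\end{thmA}

Fix a basis $v_1,\dots,v_{l_0}$ of $\sV$. Call the $\lambda$-adic Galois representation $\rho$ of $\pi$ \emph{strongly irreducible} if it is absolutely irreducible on every open subgroup of $G_F$.

\begin{thmB}[Motivic reciprocity law]
Suppose that $F$ is CM and that a twist of $\pi$ by an algebraic Hecke character is conjugate self-dual. There are a smooth projective variety $Z$ over a finite extension $F_0$ of $F$, a quotient $\mathsf M$ of a motive $h^{2s}(Z)(s)$ with a pairing $\mathsf M\otimes\mathsf M\to E$, and classes
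\[
z_1,\dots,z_{l_0}\in CH^{s+1}(Z,1)\otimes E,
\]
such that the following holds for every $\lambda$ at which $\rho$ is strongly irreducible.
\begin{enumerate}
\item There is a $G_{F_0}$-isomorphism $\mathsf M_\lambda\cong\ad\rho$ carrying the pairing to the trace form. The regulator of $z_j$ descends to a unique class $c_j\in H^1(F,\ad\rho(1))$.
\item There are a number field $F'\supset F_0$, Galois over $\Q$, and a set $\mathcal P$ of density one among the primes split in $F'$, such that for every Taylor--Wiles sequence $Q$ above $\mathcal P$,
\begin{equation}\label{e:main}
T'_Q=\sum_{j=1}^{l_0}\tr\bigl(\rho(\sigma_Q)\,c_j(\sigma_Q)\bigr)\,v_j .
\end{equation}
\end{enumerate}
\end{thmB}

The data $v_j,Z,\mathsf M,z_j$ do not depend on $p$. The pairing in (1) rules out rescaling the regulators by an arbitrary $p$-adic number. The theorem applies, for every $p$, to the base change to $F$ of a non-CM cohomological Hilbert newform with all weights at least $3$.

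For $\sigma\in G_{F(\mu_{p^\infty})}$, write $[\sigma]$ for the functional $c\mapsto\tr(\rho(\sigma)c(\sigma))$ on $H^1(F,\ad\rho(1))$. A \emph{Selmer action} consists of a finite-dimensional subspace $\mathcal S$ of this group, such as $H^1_f$, and a linear map $\mathcal S^\vee\to\End(\sH\otimes E_\lambda)$. We require that it send $[\sigma_Q]$ to $T'_Q$ for all $Q$ above $\mathcal P$ with $\sigma_Q$ in some non-empty open subset of $G_{F'(\mu_{p^\infty})}$. This is the property by which Venkatesh defines his action; see \S\ref{s:comp}.

\begin{corC}[Venkatesh's conjecture]
In the setting of Theorem B, a Selmer action exists. For any Selmer action, the motivic classes $c_j$ lie in $\mathcal S$, and $\phi\in\mathcal S^\vee$ acts as $\sum_j\phi(c_j)v_j$. Hence the exterior algebra on the functionals that are $E$-valued on motivic classes preserves $\sH$. If $\sH\otimes E_\lambda$ is free of rank one over $\bigwedge^*\mathcal S^\vee$, then the $c_j$ form a basis of $\mathcal S$.
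\end{corC}

Some comments on the proofs and their scope are in order.
\begin{itemize}
\item For Theorem A, we restrict the cohomology of a Speh representation of $\GL_{2n}$ to the boundary. The image is the graph of a rational coproduct on $\sH$, and derived Hecke operators are coderivations for it. Residual classes of this kind go back to Speh \cite{Sp} and Rohlfs--Speh \cite{RS}.

\item For Theorem B, we use the analogous residual representation of $U(n,n)$. The idea of extracting mixed motives from Eisenstein cohomology is Harder's \cite{Ha}. Our model was the appearance of units in the cohomology of Hilbert modular surfaces \cite{Cas}. The link with derived Hecke operators is Proposition \ref{p:key}, which expresses them as commutators of a Chern class with a correspondence in characteristic $q$.

\item To identify the adjoint motive, we combine the use of congruence relations in \cite{BLR,Ne} with the $p$-adic variation of Lefschetz numbers, as in \cite{Ur}. We need no patching, no Galois representations for torsion classes and no residual hypothesis. Theorem B does use Mok's classification \cite{Mok}, whose outstanding inputs are supplied by the preprints \cite{AGI,HD}.

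\item The method needs regular weight, because otherwise the residual representations are not cohomological. The conjectures of \cite{Ve,KR} are written for trivial coefficients, and what we prove is the version of Venkatesh's conjecture with regular algebraic coefficients. We do not treat the operators at $p$ of \cite{KR}. Nor do we prove that the $c_j$ are linearly independent. By \eqref{e:main} and Lemma \ref{l:uniq}, their independence is equivalent to these $T'_Q$ generating the cohomology over its bottom degree.
\end{itemize}

\subsection{Notation}

We write $\epsilon$ for the cyclotomic character and $\Fr$ for geometric Frobenius. The number field $E\subset\C$ is large enough in terms of $\pi$ alone. We let $E_\lambda$ be a large enough finite extension of its completion, with integers $\mathcal O$. We identify $\ad\rho=\End(\rho)$ with its dual by the trace form. Limits in compact sets are taken along a fixed non-principal ultrafilter on $\mathbb N$; in particular $\sigma_Q=\lim\Fr_{\fQ_i}$.

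For a reductive group $G$ over $\Q$, let $Y_G(K)$ be the arithmetic manifold of level $K$. For an algebraic representation $V$, let $H^*(Y_G,V)$ be the direct limit over $K$ of the cohomology of $Y_G(K)$. Put $\nu=|\det|$. By \cite{Cl}, at each infinite place $v$ the representation $\pi_v$ is induced from characters $\chi_{v,i}=z^{a_{v,i}}\bar z^{\,w-a_{v,i}}$. Regular weight means that
\begin{equation}\label{e:gap}
a_{v,i}-a_{v,i+1}\ge2 .
\end{equation}

Pure motives are those of Andr\'e \cite{An}, with coefficients in $E$. They form a semisimple abelian category. If $Z^\circ$ is open in a smooth projective variety $Z$, the images of the maps $H^*_c(Z^\circ)\to H^*(Z)\to H^*(Z^\circ)$ and of their composite are motives. Finite \'etale correspondences and Chern classes on $Z^\circ$ induce morphisms of the motives contained in $H^*(Z^\circ)$.

\subsection{Outline of the paper}

Sections \ref{s:dh} and \ref{s:eis} describe derived Hecke operators and residual classes at the boundary. Section \ref{s:A} proves Theorem A. Sections \ref{s:sh} and \ref{s:q} study the Shimura variety of $U(n,n)$ in characteristics $0$ and $q$. Section \ref{s:ad} finds the adjoint motive in its cohomology. Section \ref{s:B} proves Theorem B and Corollary C.

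\section{Recollections on derived Hecke operators}\label{s:dh}

Besides $\GL_n$, we use two groups $G$, each with a parabolic subgroup $P$ and Levi quotient $M$.
\begin{itemize}
\item[(L)] $G=\GL_{2n}$ over $F$, $P$ is the stabilizer of $F^n$, and $M=\GL_n\times\GL_n$.
\item[(U)] $F$ is CM and $G=U(n,n)$ is defined by the skew-hermitian matrix $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Here $P$ is the stabilizer of the isotropic subspace $F^n$, and $M=\GL(F^n)$.
\end{itemize}

Let $\fq\nmid p$ be a prime of $F$, of norm $q$, at which the adelic group has a factor $\GL_k(F_\fq)$ and the level is maximal. Points of the arithmetic manifold carry a lattice $\Lambda\subset F_\fq^k$. Let $Y_0(\fq)$ classify in addition a lattice $\Lambda'\supset\Lambda$ with $\Lambda'/\Lambda\cong\mathcal O_F/\fq$. Let $p_1$ forget $\Lambda'$, and let $p_2$ replace $\Lambda$ by $\Lambda'$. Then $T_\fq=p_{1*}p_2^*$ is the usual Hecke operator. We define $T_{\fq,j}$ in the same way, with $\Lambda'/\Lambda\cong(\mathcal O_F/\fq)^j$. Galois representations are normalized so that $\Fr_\fq$ has characteristic polynomial $\sum_j(-1)^jq^{j(j-1)/2}T_{\fq,j}X^{k-j}$.

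Suppose that $p^m\mid q-1$, and let $\fQ\mid\fq$. The generators of $\Lambda'/\Lambda$ form a torsor under $(\mathcal O_F/\fq)^\times$. Push it out by the power residue symbol, and lift roots of unity using $\fQ$. This gives $\alpha\in H^1(Y_0(\fq),\mathbb Z/p^m(1))$. Following \cite[\S1.4]{Ve}, put
\[
T'_\fQ(x)=p_{1*}(\alpha\cup p_2^*x).
\]
It acts on the finite cohomology groups of a lattice in the coefficients, modulo $p^m$. For a Taylor--Wiles sequence $Q$, we obtain $T'_Q$ by taking the limit of the $T'_{\fQ_i}$, then the inverse limit over $m$, and inverting $p$.

Transfer along a finite covering commutes with base change and with connecting maps. So $T'_Q$ is independent of the lattice, commutes with the finite adelic group, and anticommutes with connecting maps. In particular it acts on $\sH$.

Twisting $\pi$ by an algebraic Hecke character amounts to cup product with an eigenclass of degree zero. It multiplies $T'_Q$ and $\rho(\sigma_Q)$ by the same scalar, which is $1$ for a power of $\nu$. Our theorems are therefore invariant under twisting.

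In cases (L) and (U), let $Y_P\to Y_G$ be the covering obtained by dividing by $P(\Q)$ instead of $G(\Q)$. It is homotopy equivalent to the Borel--Serre face of $P$. Kostant's theorem gives
\begin{equation}\label{e:kos}
H^*(Y_P,V)=\bigoplus_{\ell}\ \bigoplus_{U\subset H^\ell(\mathfrak n,V)}\operatorname{Ind}_{P(\mathbb A_f)}^{G(\mathbb A_f)}H^{*-\ell}(Y_M,U).
\end{equation}
Here $\mathfrak n$ is the nilradical, $U$ runs over irreducible summands, and induction is unnormalized. Over $Y_P$, the correspondence $Y_0(\fq)$ splits into the part where $\Lambda'\cap F_\fq^n\ne\Lambda\cap F_\fq^n$ and its complement. Accordingly we write $T_\fq=T_\fq^{\rm sub}+T_\fq^{\rm quo}$, and likewise for $T'$.

\begin{lem}\label{l:bdy}
On each summand of \eqref{e:kos}, the operators $T_\fq^{\rm sub}$ and $T_Q^{\prime\,\rm sub}$ are induced by $T_\fq$ and $(-1)^\ell T'_Q$ for the first factor $\GL_n$ of $M$. In case \textup{(L)}, $T_Q^{\prime\,\rm quo}$ is induced by $(-1)^\ell T'_Q$ for the second factor.
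\end{lem}

\begin{proof}
At finite level, $Y_P$ is a finite union of fibrations over manifolds $Y_M(K_M)$. First consider classes pulled back from the base.

In the first part of the correspondence, $\Lambda'$ is determined by $\Lambda'\cap F_\fq^n$. In the second part, in case (L), there are $q^n$ lattices $\Lambda'$ with a given image in $F_\fq^{2n}/F_\fq^n$. In both parts the line $\Lambda'/\Lambda$ is pulled back from the correspondence on $Y_M$. Since $q^n\to1$ along $Q$, the projection formula proves the claim, without sign, for pulled-back classes in $H^*(Y_P,U)$.

For algebraic representations, $\operatorname{Ext}^\ell_P(U,V)=\Hom_M(U,H^\ell(\mathfrak n,V))$. So the summand of \eqref{e:kos} is embedded by pullback followed by the $\ell$ connecting maps of a Yoneda extension. These commute with $T^{\rm sub}_\fq$ and anticommute with the derived operators.
\end{proof}

\section{Generalities on residual Eisenstein cohomology}\label{s:eis}

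In case (L), let $I(s)$ be the normalized induction of $\pi\nu^{(n-1)/2+s}\otimes\pi\nu^{(n-1)/2-s}$.

In case (U), we twist $\pi$ so that $\pi=\pi_1\nu^{(n-1)/2}$, where $\pi_1$ is unitary and conjugate self-dual and $L(s,\pi_1,\mathrm{As}^+)$ has a pole at $s=1$. This is possible because a conjugate self-dual cohomological representation has sign $(-1)^{n-1}$ \cite[\S2.5]{Mok}. At each infinite place, $\pi_1$ is induced from characters $(z/\bar z)^{k_i}$ with $k_i\in\mathbb Z$ and $k_i-k_{i+1}\ge2$. Let $I(s)$ be the normalized induction of $\pi_1\nu^s$.

Put $I^\pm=I(\pm\frac12)$. Thus $I^-$ is the unnormalized induction of $\pi\nu^{n-1}\otimes\pi$ in case (L), and of $\pi$ in case (U). By \eqref{e:gap}, $I^\pm$ has the infinitesimal character of $V^\vee$ for an irreducible algebraic representation $V$ of $G$. For a module $\mathscr B$, we write $H^*(\mathscr B)$ for the relative Lie algebra cohomology of $\mathscr B\otimes V$, modulo the split centre.

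Let $\fm$ be the common Hecke eigensystem of $I^\pm$ at almost all places. The generalized $\fm$-eigenspace in \eqref{e:kos} is $\cH^+\oplus\cH^-$. Up to a shift in degree,
\[
\cH^-=I_f^-\otimes(\sH\otimes\sH)\ \text{ in case (L)},\qquad \cH^-=I^-_f\otimes\sH\ \text{ in case (U)}.
\]
In case (U), the shift for $I(s)$ counts the pairs $(i,j)$ with $k_i+s>k_j-s$, over all infinite places. So $\cH^-$ begins in degree $2q_0$, and $\cH^+$ begins in degree $dn^2\ge2q_0+2$.

Let $\mathscr A$ be the generalized $\fm$-eigenspace in the automorphic forms on $G$ on which the split centre acts as on $V^\vee$. Let $\mathscr A_2$ be its essentially square-integrable part. The Eisenstein series of $I(s)$ have a pole at $s=\frac12$, and their residues form an irreducible representation $J\subset\mathscr A_2$. Its constant term embeds $J$ in $I^-$. In case (L) this is \cite{MW1}, and $\mathscr A_2=J$. In case (U) the pole is given by \cite{GS}. There $J$ is the product of the local Langlands quotients of $I^+$, because $\pi_1$ is tempered \cite{Car}.

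\begin{prop}\label{p:eis}
The $\fm$-part of the cohomology of the Borel--Serre boundary is $\cH^+\oplus\cH^-$. Restriction followed by projection to $\cH^+$ fits into an exact sequence
\[
\cdots\to H^i(\mathscr A_2)\to H^i(Y_G,V)_\fm\to\cH^{+,i}\to H^{i+1}(\mathscr A_2)\to\cdots .
\]
On $H^*(J)$, restriction to the boundary is induced by $J\to I^-$.
\end{prop}

\begin{proof}
We use the Jacquet--Shalika classification, after base change \cite{Mok} in case (U). It shows that the only cuspidal data on proper Levi subgroups with eigensystem $\fm$ are those of $I^\pm$. This proves the first claim.

It also shows that the only constant term on $\mathscr A$ is a map $\mathscr A\to I^+[H]\oplus I^-[H]$, where $H$ is the logarithmic height. By Franke's theorem \cite{Fr}, $H^*(\mathscr A)=H^*(Y_G,V)_\fm$. Moreover $H^*(I^\pm[H])=\cH^\pm$, and the constant term induces restriction.

The Eisenstein series of a flat section $f_s$ has constant term $f_s+M(s)f_s$. For $k\ge0$, its $k$th Laurent coefficient at $s=\frac12$ therefore has component $H^kf_{1/2}/k!$ in $I^+[H]$. So $\mathscr A\to I^+[H]$ is surjective. Its kernel is $\mathscr A_2$, by Langlands' criterion \cite[I.4.11]{MW2}.
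\end{proof}

\section{Rationality of the derived Hecke action}\label{s:A}

This section concerns case (L). Let $\mathfrak a$ be the space of $s=(s_{v,i})\in\C^{dn}$ with sum zero. Deforming $\chi_{v,i}$ to first order in the direction $\nu^{s_{v,i}}$ gives a self-extension of $\pi_\infty$. Its connecting map is a degree one operator on $\sH_\C$. This is the action of \cite[\S3]{PV}. By \cite[III.3.3]{BW}, $\sH_\C$ is free over $\bigwedge^*\mathfrak a$ on a generator $h_0\in\sH^{q_0}$. Tensor products of operators will follow the Koszul sign rule.

\begin{prop}\label{p:R}
There is an $E$-subspace $\mathsf R\subset\sH\otimes\sH$ such that:
\begin{enumerate}
\item $\mathsf R_\C$ is generated from $h_0\otimes h_0$ by the operators $s\otimes1+1\otimes s$, for $s\in\mathfrak a$;
\item $T'_Q\otimes1+1\otimes T'_Q$ maps $\mathsf R\otimes E_\lambda$ into $\mathsf R\otimes E_\lambda(1)$.
\end{enumerate}
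\end{prop}

\begin{proof}
Consider the classes in $\cH^-$ that are restrictions from $Y_G$. Let $\mathsf R$ be the smallest subspace such that they all lie in $I_f^-\otimes\mathsf R$. Restriction is defined over $E$ and commutes with $T'_Q$. So (2) follows from Lemma \ref{l:bdy}.

By Proposition \ref{p:eis}, $\mathsf R_\C$ is the image of
\[
H^*(J_\infty)\to H^*(I_\infty^-)\to\sH_\C\otimes\sH_\C .
\]
The middle term is free of rank one over the exterior algebra on the deformations $\mathfrak a\oplus\mathfrak a\oplus\C\,dH$ of the inducing character. The second map is reduction modulo $dH$.

For $i\ne j$, the ratio of $\chi_{v,j}\nu^{1/2}$ to $\chi_{v,i}\nu^{-1/2}$ is $z^{1+k}\bar z^{1-k}$, where $|k|\ge2$ by \eqref{e:gap}. The two exponents have opposite signs, so the corresponding principal series of $\GL_2(\C)$ is irreducible. Intertwining operators therefore identify $I_v^-$, together with its small deformations, with
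\[
I'_v=\operatorname{Ind}\bigl(\chi_{v,1}\nu^{-1/2},\chi_{v,1}\nu^{1/2},\dots,\chi_{v,n}\nu^{-1/2},\chi_{v,n}\nu^{1/2}\bigr).
\]
The unique irreducible submodule $J_v$ becomes the induction of the character $\bigotimes_i\chi_{v,i}\circ\det$ of $\GL_2(\C)^n$.

By Shapiro's lemma and Kostant's theorem, $H^*(J_\infty)\to H^*(I'_\infty)$ is then a shift of a restriction map in continuous cohomology with trivial coefficients. It is restriction from $\GL_2(\C)^{dn}$ to its diagonal torus, modulo the split centre. The continuous cohomology of $\GL_2(\C)$ is an exterior algebra on $\log\nu$ and a class of degree $3$. The latter vanishes on the torus for reasons of degree. So the image is the exterior algebra on the pairs $(s,s)$ with $s\in\mathfrak a$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Let $\sV$ be the space of degree one endomorphisms $v$ of $\sH$ such that $v\otimes1+1\otimes v$ preserves $\mathsf R$. This is a linear condition, so $\sV$ commutes with extension of scalars. Part (2) follows from Proposition \ref{p:R}(2). It remains to show that $\sV_\C=\mathfrak a$.

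Identify $\sH_\C$ with $\bigwedge^*\mathfrak a$. Then $\mathsf R_\C$ is the image of the coproduct $\Delta$, and $\mathfrak a\subset\sV_\C$. Conversely, let $v\in\sV_\C$, and write $(v\otimes1+1\otimes v)\Delta(x)=\Delta(y)$. Applying the counit to the second factor gives $y=vx$. So the transpose of $v$ is a derivation of $\bigwedge^*\mathfrak a^\vee$ of degree $-1$. Every such derivation is contraction with an element of $\mathfrak a$.
\end{proof}

\section{Cohomology of the unitary Shimura variety}\label{s:sh}

From now on we are in case (U). Let $\tau$ run over a CM type containing the inclusion $\tau_0:F\subset\overline\Q$. Choose a principal congruence subgroup $K$ of level $N\ge3$ with $J_f^K\ne0$, and take all cohomology at this level.

The variety $X=Y_G(K)$ has dimension $dn^2$. It is a union of components of a PEL moduli space, with universal abelian scheme $\mathcal B$. Let $\omega_\tau$ be the $\tau$-part of the Hodge bundle, of rank $n$, and put $L_\tau=c_1(\omega_\tau)$. The determinant $\omega$ of the whole Hodge bundle satisfies $c_1(\omega)=2\sum_\tau L_\tau$ rationally.

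The $\tau$-parts $\mathcal T_\tau$ of the Tate module of $\mathcal B$ have rank $2n$. For a dominant weight $\mu=(\mu_\tau)$, let $\cV_\mu$ be the tensor product of the corresponding Schur functors of the $\mathcal T_\tau$. The representation $V$ gives such a sheaf $\cV$, whose Tate twist we fix below.

\subsection{The square-integrable cohomology}

\begin{prop}\label{p:aut}
The space $H^*(\mathscr A_2)$ lies in even degrees, and each Chern character class $\mathrm{ch}_2(\omega_\tau)$ acts on it by zero. The multiplicity space of $J_f$ in it is $\sP=\bigotimes_\tau\sP_\tau$, where:
\begin{enumerate}
\item $L_\tau$ acts on the factor $\sP_\tau$ and satisfies hard Lefschetz about degree $n^2$;
\item $\sP_\tau$ begins with a line in degree $n^2-n$, and has dimension $n^2$ in degree $n^2-n+2$;
\item $J_f^K\otimes\sP^{2q_0}$ injects into $\cH^-$.
\end{enumerate}
\end{prop}

\begin{proof}
The Arthur parameter $\pi_1\boxtimes[2]$ is simple. So $\mathscr A_2$ is the sum of all members of its packet \cite[Theorem 2.5.2]{Mok}. The local packets are multiplicity free at finite places \cite{Moe}. At infinite places they are Adams--Johnson packets \cite{AMR}. Their members are the cohomological modules with Levi subgroups $\prod_{i=1}^nU(a_i,2-a_i)$, where $\sum a_i=n$.

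If $k$ of the factors are $U(1,1)$, then $k\equiv n\pmod2$. By \cite[Theorem 5.5]{VZ}, the cohomology of the module is that of the compact dual $(\mathbb P^1)^k$, shifted by $n^2-k$. Invariant forms act through restriction to this compact dual. There $L_\tau$ is ample up to sign, and $\omega_\tau$ is a sum of line bundles, each pulled back from one factor. So $\mathrm{ch}_2(\omega_\tau)$ vanishes. One member has $k=n$, and $n(n-1)$ members have $k=n-2$. This proves everything except (3).

The member with $k=n$ is $J_\tau$ \cite[Theorem 6.16]{VZ}. For (3) it is therefore enough to show that the cochain complex of $I_\tau^-$ vanishes below degree $n^2-n$; compare \cite{RS,HR}. Let $T_0=U(1)^n$ be the compact part of the diagonal torus, and let $\mathfrak p$ be the complexified tangent space of the symmetric domain. By Frobenius reciprocity, the cochains of degree $r$ are
\[
\Hom_{T_0}\bigl(\textstyle\bigwedge^r\mathfrak p\otimes V_\tau^\vee,\chi\bigr),\qquad\chi=(2k_1,\dots,2k_n).
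\]
The highest $T_0$-weight of $V_\tau^\vee$ is $\chi-2\sum_{i<j}(e_i-e_j)$. The non-zero weights of $\mathfrak p$ are the $e_i-e_j$, each occurring twice. So $\chi$ can occur only if $r\ge n(n-1)$.
\end{proof}

Let $H_{\rm sq}$ be the image of $H^*(\mathscr A_2)$ in $H^*(X,\cV)_\fm$. By Proposition \ref{p:eis}, it is the preimage of $\cH^-$ under restriction, and $H^i(\mathscr A_2)=H^i_{\rm sq}$ for $i\le2q_0+2$.

Fix a non-zero $E$-rational vector $u\in J_f^K$. Let $\overline\sP\subset H_{\rm sq}$ be the image of $u\otimes\sP$. It is cut out of $H_{\rm sq}$ by a Hecke operator. Let $\xi\in\overline\sP{}^{2q_0}$ be the class that restricts to $u\otimes h_0$. Put
\[
W=\overline\sP{}^{\,2q_0+2}(1)=\bigoplus_\tau W_\tau ,
\]
where $W_\tau$ is the part lying in lowest degree in all factors other than $\tau$. Thus $\dim W_\tau=n^2$ and $L_\tau\xi\in W_\tau$. This decomposition is defined over $\C$ for now. We show below that it is motivic.

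\subsection{Weights and pairings}

We use the compactifications of \cite{FC,La1}. Let $F_0\supset F$ be a number field, Galois over $\Q$, over which $X$, its cusps and the finitely many Hecke operators above are defined. We will enlarge it finitely often, independently of $p$.

Let $\partial$ be the preimage of $X$ in the spectra of the completed local rings of the minimal compactification $X^*$ at its zero-dimensional cusps. Then $H^*(\partial)=H^*(Y_P)$. By Proposition \ref{p:eis}, $H^*(X,\partial)_\fm=H^*_c(X)_\fm$. The bundle $\omega$ extends to $X^*$, so it is trivial near these cusps. Hence $c_1(\omega)$ has a canonical Galois-invariant lift $\widetilde L\in H^2(X,\partial;\mathbb Z_p(1))$.

By Pink's theorem \cite{Pi}, after enlarging $F_0$, the group $G_{F_0}$ acts on each summand of \eqref{e:kos} by a power of $\epsilon$. We twist $\cV$ so that the action on $\cH^-$ is trivial. Then $\xi$ is Galois-invariant.

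\begin{lem}\label{l:wt}
The sheaf $\cV$ has weight $-2q_0$, and $W$ lies in interior cohomology. The odd-degree part of $H^*(X,\cV)_\fm$ lies in degrees at least $2q_0+3$, and has weights at least $3$.
\end{lem}

\begin{proof}
The class $c_1(\omega)\xi$ is non-zero by hard Lefschetz. It is interior, since it lifts to $\widetilde L\xi$. Interior cohomology is pure, and this determines the weight of $\cV$. Hence $H^i(X,\cV)$ has weights at least $i-2q_0$. So $H^{2q_0+2}_{\rm sq}$ maps to zero in $\cH^-$, and is interior. Finally, the odd-degree part injects into $\cH^+$, which vanishes below degree $2q_0+2$.
\end{proof}

Conjugating the action of $\mathcal O_F$ on $\mathcal B$ defines an involution $\vartheta$ of $X$. On $G$ it is entrywise conjugation. It fixes each $L_\tau$, and $\vartheta^*\cV\cong\cV^\vee(2q_0)$. Since $\pi_1^c\cong\pi_1^\vee$, it carries $J$ to $J^\vee$. For interior classes in $\overline\sP$ of complementary degrees, put
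\[
\beta(x,y)=\int_Xx\cup\vartheta^*(t_0y).
\]
Here $t_0$ is a fixed Hecke operator such that $u$ pairs non-trivially with $t_0u$. On $W$, define
\[
\langle x,y\rangle_\tau=\beta(x,L_\tau^{n-2}\Omega_\tau y),\qquad\Omega_\tau=\prod_{\tau'\ne\tau}L_{\tau'}^n .
\]

The map $H^*_c\to H^*$ factors through $L^2$-cohomology, whose $\fm$-part is $H^*(\mathscr A_2)$ \cite{BC}. So these pairings are computed by Poincar\'e duality on $\sP$. By hard Lefschetz, $\langle\ ,\ \rangle_\tau$ is non-degenerate on $W_\tau$, and its radical on either side is $\bigoplus_{\tau'\ne\tau}W_{\tau'}$. Also $\langle L_\tau\xi,L_\tau\xi\rangle_\tau\in E^\times$.

The sheaf $\cV$ is cut out of the cohomology of a fibre power $Z^\circ$ of $\mathcal B$ by endomorphisms. So $W$ is a motive and the pairings are morphisms of motives. Each $W_\tau$ is the intersection of the radicals of the other pairings, and is therefore a submotive. The same description gives
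\begin{equation}\label{e:Wtau}
x\in W,\quad L_\tau^nx=0\quad\Longrightarrow\quad x\in W_\tau .
\end{equation}

\section{Hecke correspondences in characteristic $q$}\label{s:q}

Let $q\ne p$ be a large prime split in $F_0$, let $\fQ\mid q$, and put $\fq_\tau=\tau^{-1}\fQ$. The toroidal boundary is a relative normal crossings divisor at $\fQ$. So $\fQ$ identifies the cohomology of $X$ and $\partial$ with that of their geometric special fibres $X_s$ and $\partial_s$.

The $q$-divisible group $\mathcal G_\tau=\mathcal B[\fq_\tau^\infty]$ has height $2n$ and dimension $n$. A finite subgroup $\mathcal K\subset\mathcal G_\tau$ determines a quasi-isogeny that preserves the polarization. It is $\mathcal G_\tau\to\mathcal G_\tau/\mathcal K$ on $\mathcal G_\tau$, the inverse of the dual isogeny on $\mathcal G_\tau^\vee$, and an isomorphism elsewhere.

In the moduli space of such subgroups over $X_s$, let $C_{\tau,j}$ be the reduced closure of the ordinary locus on which $\mathcal K$ is geometrically $\mu_q^j$. Its projections $p_1,p_2$ to $X_s$ are proper, and $p_1$ is finite \'etale over the ordinary locus. Put $A_{\tau,j}=p_{1*}p_2^*$, and
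\[
A_{\fQ,\tau}=A_{\tau,1},\qquad\Phi_\fQ=\prod_\tau q^{n(n-1)/2}A_{\tau,n}.
\]
These operators commute with $\Fr_\fQ$ and with Hecke operators. For $\gamma\in G_{F_0}$ we have $\gamma A_{\fQ,\tau}\gamma^{-1}=A_{\gamma\fQ,\tau}$.

\begin{prop}[Congruence relation]\label{p:cong}
The ring $\bigotimes_\tau\Q[x_{\tau,1},\dots,x_{\tau,2n}]^{S_n\times S_n}$ acts on $H^*(X,\cV_\mu)$ as follows. The $j$th elementary symmetric function of $x_{\tau,1},\dots,x_{\tau,n}$ acts as $q^{j(j-1)/2}A_{\tau,j}$. That of $x_{\tau,1},\dots,x_{\tau,2n}$ acts as $q^{j(j-1)/2}T_{\fq_\tau,j}$. Moreover $\Phi_\fQ=\psi_\mu(\Fr_\fQ)\Fr_\fQ$ for a continuous character $\psi_\mu$ of $G_{F_0}$.
\end{prop}

\begin{proof}
The group is split at $q$. So the ordinary locus is dense in the moduli space of $q$-isogenies, and Hecke correspondences specialize to it through the partial Satake transform to the Levi subgroup $\prod_\tau\GL_n\times\GL_n$. This is Wedhorn's theorem \cite{We}; see also \cite[\S4.2]{Moo}, and \cite[VII.4]{FC} for the action on cohomology. The first assertion writes it in Satake variables.

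Enlarge $F_0$ so that a CM abelian variety of type $\{\bar\tau\}$ and its $N$-torsion are defined over it. Its Frobenius element $\varpi_\fQ\in\mathcal O_F$ generates $\prod_\tau\bar\fq_\tau$. It satisfies $\varpi_\fQ\bar\varpi_\fQ=q$ and $\varpi_\fQ\equiv1\bmod N$. Thus $\prod_\tau A_{\tau,n}$ is given by the Frobenius isogeny of $\mathcal B$ divided by $\varpi_\fQ$. The scalar by which $\varpi_\fQ$ acts on $\cV_\mu$ is the value of an algebraic Hecke character.
\end{proof}

Fix $\tau$, and write $A=A_{\fQ,\tau}$ and $C=C_{\tau,1}$. Let $\mathcal L$ be the Oort--Tate line bundle \cite{OT} of the group $\mathcal K$ of order $q$ over $C$. The Oort--Tate presentation of $\mathcal K$ computes its co-Lie complex as $[\mathcal L^q\to\mathcal L]$. The isogeny computes it as $[p_2^*\omega_\tau\to p_1^*\omega_\tau]$. The Cartier dual of $\mathcal K$ has Oort--Tate bundle $\mathcal L^{-1}$. Hence
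\begin{equation}\label{e:OT}
[p_2^*\omega_\tau]-[p_1^*\omega_\tau]=[\mathcal L^q]-[\mathcal L]\ \text{ in }K_0(C),\qquad p_2^*\omega\otimes p_1^*\omega^{-1}\cong\mathcal L^{2(q-1)} .
\end{equation}

\begin{lem}\label{l:comm}
The operator $A$ commutes with $L_{\tau'}$ for $\tau'\ne\tau$, and $[[A,L_\tau],L_\tau]$ is a multiple of $[A,\mathrm{ch}_2(\omega_\tau)]$. The adjoint of $A$ for $\beta$ is $T_{\fq_\tau}-A$.
\end{lem}

\begin{proof}
The quasi-isogeny identifies the two pullbacks of $\omega_{\tau'}$. By \eqref{e:OT} and the projection formula, both commutators are non-zero rational multiples of $x\mapsto p_{1*}(c_1(\mathcal L)^2\cup p_2^*x)$.

Transposition followed by $\vartheta$ replaces $\mathcal K$ by its Cartier dual. So it preserves $T_{\fq_\tau}$, and exchanges the multiplicative and \'etale parts of its special fibre. The multiplicative part is $C$, with multiplicity one.
\end{proof}

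Derived Hecke operators enter the geometry through the next proposition. We write $\delta$ for the connecting map of the pair $(X,\partial)$.

\begin{prop}\label{p:key}
The operator $A$ acts on the long exact sequence of $(X,\partial)$, and it acts on $H^*(\partial)$ as $T^{\rm sub}_{\fq_\tau}$. Suppose that $\tau=\tau_0$ and $p^m\mid q-1$. Then for $x\in H^i(X,\cV/p^m)$,
\[
A(\widetilde L\cup x)-\widetilde L\cup Ax=\pm2\,\delta\bigl(T_\fQ^{\prime\,\rm sub}(x|_\partial)\bigr)\quad\text{in }H^{i+2}(X,\partial;\cV/p^m)(1).
\]
The sign is independent of $\fQ$, $m$ and $x$.
\end{prop}

\begin{proof}
Form $\partial$ for the integral model over the Witt vectors of $\overline{\mathbb F}_q$, and call the result $\partial_{\rm int}$. It is open in the part of the toroidal compactification lying over the completed local rings. There $\mathcal B$ extends to a semi-abelian scheme which is a torus along the closed fibre.

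The $\fq_\tau$-torsion of this torus lifts to a multiplicative subgroup of $\mathcal G_\tau$ of order $q^n$. Its subgroups of order $q$ are classified by a finite \'etale cover $p_1:\partial'_{\rm int}\to\partial_{\rm int}$. The isogenous semi-abelian scheme is again totally degenerate along the closed fibre. So it defines a second map $p_2:\partial'_{\rm int}\to\partial_{\rm int}$. Let $\alpha\in H^1(\partial'_{\rm int},\mu_{p^m})$ be induced by the torsor of generators of the \'etale group $\mathcal K^\vee$.

On the special fibre, $\partial'_s=C\times_{p_1}\partial_s$. So $p_2^*$ and $p_{1*}$ are defined on relative cohomology, and $A$ acts on the long exact sequence.

Over $\C$, the toric part of the first homology of $\mathcal B$ is the subspace $F^n$ fixed by $P$. So there $\partial'_{\rm int}$ gives the correspondence $T^{\rm sub}_{\fq_\tau}$, and $\alpha$ gives the class of \S\ref{s:dh} up to sign. Because the boundary has relative normal crossings, $H^*(\partial_{\rm int})$ restricts isomorphically to both $H^*(\partial_s)$ and $H^*(Y_P)$. These restrictions commute with pullback, cup product and \'etale transfer. Thus, on $H^*(\partial_s)$, the operator $p_{1*}p_2^*$ is $T^{\rm sub}_{\fq_\tau}$, and $p_{1*}(\alpha\cup p_2^*(\cdot))$ is $\pm T_\fQ^{\prime\,\rm sub}$.

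The left side of the formula is $p_{1*}(\kappa\cup p_2^*x)$, where
\[
\kappa=p_2^*\widetilde L-p_1^*\widetilde L\in H^2(C,\partial'_s;\mu_{p^m}).
\]
It remains to prove that $\kappa=\pm2\delta(\alpha)$. By \eqref{e:OT}, $\kappa$ is the relative Chern class of $\mathcal L^{2(q-1)}$ with some trivialization $t$ on $\partial'_s$. This bundle is a $p^m$th power on all of $C$. By the Kummer sequence, $\kappa$ is therefore $\pm\delta$ of the torsor of $p^m$th roots of $t$ in $\mathcal L^{2(q-1)/p^m}$.

This torsor does not depend on $t$. Indeed, normalize the completed local rings of $X_s^*$ in $\partial'_s$. This gives normal strictly henselian rings, in whose spectra the complement of $\partial'_s$ has codimension $d(2n-1)\ge2$. So every unit on $\partial'_s$ extends, and is a $p^m$th power.

On $\partial'_s$ the group $\mathcal K$ is multiplicative. There the map $d\log$ identifies $\mathcal L=\omega_{\mathcal K}$ with the line bundle of the $\mathbb F_q^\times$-torsor of generators of $\mathcal K^\vee$. This trivializes $\mathcal L^{q-1}$. Take for $t$ the square of this trivialization. Its torsor of roots is $2\alpha$.
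\end{proof}

Let $\rho_\tau$ be the representation of $G_{F_0}\subset G_{\tau F}$ obtained from $\rho$ by transport along $\tau$. Put $a=\tr\rho_\tau(\Fr_\fQ)$. The eigensystem $\fm$ corresponds to $\rho\oplus\rho(-1)$, so $T_{\fq_\tau}=(1+q)a$ on $H_{\rm sq}$.

\begin{cor}\label{c:B}
The operator $B=A-a$ preserves $\overline\sP$ and kills $\xi$. For $\eta=\xi$ and for $\eta=\Omega_\tau\xi$,
\begin{equation}\label{e:BL}
BL_\tau^k\eta=kL_\tau^{k-1}BL_\tau\eta\qquad(k\ge1).
\end{equation}
Moreover $BL_\tau\xi\in W_\tau$.
\end{cor}

\begin{proof}
By Lemma \ref{l:bdy} and Proposition \ref{p:key}, $A$ acts on $\cH^-$ as $a$. So it preserves $H_{\rm sq}$ and $\overline\sP$, and $B\xi=0$. By Proposition \ref{p:aut} and Lemma \ref{l:comm}, $[B,L_\tau]$ commutes with $L_\tau$ on $H_{\rm sq}$. This gives \eqref{e:BL}. Taking $k=n+1$ gives $L_\tau^nBL_\tau\xi=0$, and \eqref{e:Wtau} applies.
\end{proof}

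\section{The adjoint motive}\label{s:ad}

Assume from now on that $\rho$ is strongly irreducible. We need to know $A_{\fQ,\tau}$ on the Frobenius invariants of $W$. The congruence relation does not determine it there, because the eigenvalue $1$ is repeated. We therefore approximate $\cV$ $p$-adically by sheaves for which no eigenvalue is repeated.

Let $S$ be the set of primes dividing $Np$ or ramified in $F_0$. Let $F'$ be the compositum of the finitely many extensions of $F_0$ of degree at most $2n$ that are unramified outside $S$. Put $\Gamma=G_{F'}$.

A \emph{word} is a product of operators $A_{\fQ,\tau}$, operators $\Phi_\fQ$ and Hecke operators outside $S$. The places $\fQ$ may vary within a word. We write $\operatorname{str}$ for the alternating sum of traces, and $\mu$ for the weight of $\cV$.

\begin{lem}\label{l:cont}
For each $m$ there is an integer $N_m\ge1$ with the following property. If $\mu'\equiv\mu\bmod N_m$, then for every word $w$,
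\[
\operatorname{str}(w\mid H^*(X,\cV_{\mu'}))\equiv\operatorname{str}(w\mid H^*(X,\cV_\mu))\pmod{p^m}.
\]
\end{lem}

\begin{proof}
Put $R=\mathcal O/p^m$ and $\Delta=\prod_\tau\GL_{2n}(R)$. The bases of the $\mathcal T_\tau/p^m$ form a $\Delta$-torsor on $X$, to which all our correspondences lift. Its cohomology is computed by a bounded complex of finitely generated projective $R[\Delta]$-modules, on which $w$ is represented by a chain map. Tensoring with the Schur module $V_{\mu'}(R)$ computes $R\Gamma(X,\cV_{\mu'}/p^m)$. So modulo $p^m$ the supertrace is $\sum_{g\in\Delta}b_g\tr(g\mid V_{\mu'})$, with $b_g\in R$ independent of $\mu'$.

By the Jacobi--Trudi formula, the trace of $g\in\GL_{2n}(R)$ is $\det(h_{\mu'_i-i+j}(g))$. The complete symmetric functions $h_k(g)$ satisfy a linear recurrence whose extreme coefficients are units, and we use it to extend them to all $k\in\mathbb Z$. Since $R$ is finite, they are periodic in $k$.
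\end{proof}

For a tuple $r=(r_\tau)$ of $2n$-dimensional representations of $\Gamma$, put $\mathbf S(r)=\bigotimes_\tau\bigwedge^nr_\tau$. For $\sigma\in\Gamma$, define three \emph{model operators} on $\mathbf S(r)$:
\begin{itemize}
\item $\Phi(\sigma)$ is the natural action of $\sigma$;
\item $A_\tau(\sigma)$ is the action of $r_\tau(\sigma)$, viewed in $\mathfrak{gl}_{2n}$, on the factor $\tau$;
\item $T_\tau(\sigma)$ is the scalar $\tr r_\tau(\sigma)$.
\end{itemize}

\begin{lem}\label{l:gen}
Suppose that $\mu'$ lies outside a certain finite union of proper affine subspaces. There are a filtration of $H^*(X,\cV_{\mu'})$, stable under Hecke operators outside $S$, and a set of density one among the primes split in $F'$, with the following property. Each graded piece embeds in some $\mathbf S(r)$. For $\fQ$ above the set, the operators $\Phi_\fQ$, $A_{\fQ,\tau}$ and $T_{\fq_\tau}$ preserve the filtration, and act on graded pieces as the model operators of $\Fr_\fQ$.
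\end{lem}

\begin{proof}
Let $h=(h_{\tau,i})$ be the infinitesimal character. We assume that it satisfies no non-trivial affine relation with integer coefficients below a bound depending on $n$ and $d$. We treat one generalized Hecke eigenspace at a time.

\emph{Step 1: the Galois representation.} By \cite{Fr,Mok}, the eigensystem base changes to a conjugate self-dual isobaric sum of cuspidal representations. Its weights are $h_{\tau,i}$ at $\tau$ and $-h_{\tau,i}$ at $\bar\tau$. For a given summand, Clozel's purity lemma \cite{Cl} matches its indices $i$ at $\tau$ with its indices $i'$ at $\bar\tau$, so that $h_{\tau,i}-h_{\tau,i'}$ is constant.

If the summand has degree at least $2$, our assumption forces $i'=i$. Its conjugate dual is then a summand with the same weights, so the two coincide. Thus every summand is a character or is conjugate self-dual. The eigensystem therefore has a semisimple Galois representation, unramified outside $S$, with Hodge--Tate weights $h$ up to a fixed sign and shift \cite[Theorem 2.1.1]{BGGT}. Let $r_\tau$ be its transport along $\tau$.

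\emph{Step 2: monodromy.} Let $\mathbf D$ be the derived group of the connected monodromy group of $r=(r_\tau)$ in $\prod_\tau\GL_{2n}$. Up to conjugacy there are finitely many possibilities for $\mathbf D$. By Sen's theorem, the Hodge--Tate cocharacter lies in the product of $\mathbf D$ and its connected centralizer. By the assumption on $h$, this product has maximal rank, so it is a Levi subgroup. Hence $\mathbf D=\prod\mathrm{SL}_{n_k}$, where the blocks are the irreducible summands of the $r_\tau$ under the connected monodromy group.

The blocks of $r_\tau$ are pairwise non-isomorphic, since $h$ is regular. They are permuted by $G_{F_0}$, and $\Gamma$ fixes each of them by the definition of $F'$. So the Zariski closure $\mathbf G$ of $r(\Gamma)$ satisfies
\[
\textstyle\prod\mathrm{SL}_{n_k}\subset\mathbf G\subset\prod\GL_{n_k}.
\]
The weights of $\mathbf S(r)$ take distinct values on $h$, and every component of $\mathbf G$ meets the diagonal torus. So $\Phi(\sigma)$ has distinct eigenvalues outside a closed subset of $\Gamma$ of measure zero. By Chebotarev's theorem, this holds for all $\Fr_\fQ$ above a set of primes of density one.

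\emph{Step 3: the graded pieces.} Twist the Galois action on cohomology by $\psi_{\mu'}$, so that $\Fr_\fQ=\Phi_\fQ$. Take a composition series for $\Gamma$ and the Hecke operators, and let $U$ be a graded piece. By Proposition \ref{p:cong} and density, every $\sigma\in\Gamma$ satisfies on $U$ its characteristic polynomial on $\mathbf S(r)$.

This relation extends to the reductive monodromy group of $r\oplus U$. The kernel of its projection to $\mathbf G$ is then normal and unipotent, hence trivial. So $U$ is an irreducible representation of $\mathbf G$. On each component of the diagonal subgroup of $\mathbf G$, its highest weight agrees with a weight of $\mathbf S(r)$. It is the same weight on all components, since these weights are distinct on the identity component. As $\mathbf S(r)$ is a sum of minuscule representations, $U$ occurs in it.

Finally, suppose that $\Phi(\Fr_\fQ)$ has distinct eigenvalues. Localize the ring of Proposition \ref{p:cong} at our eigensystem. By Nakayama's lemma, it is generated by $\Phi_\fQ$ over the spherical Hecke algebra. So $A_{\fQ,\tau}$ is a polynomial in $\Phi_\fQ$ with Hecke coefficients. The same polynomial expresses $A_\tau(\Fr_\fQ)$ in terms of $\Phi(\Fr_\fQ)$.
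\end{proof}

Choose weights $\mu_m\equiv\mu\bmod N_m$ as in Lemma \ref{l:gen}. Let $\mathcal P_m$ be the corresponding sets of primes. Shrink them so that they decrease and $\mathcal P_m$ contains no prime below $m$.

Call a sequence $Q=(\fQ_i)$ \emph{good} if, for each $m$, almost all $\fQ_i$ lie above $\mathcal P_m$. It need not be a Taylor--Wiles sequence. Every element of $\Gamma$ equals $\sigma_Q$ for some good $Q$. Our operators preserve lattices, so along $Q$ they have limits $\Phi_Q$, $A_{Q,\tau}$ and $T_{Q,\tau}$. Let $\mathcal F$ be the free associative $E_\lambda$-algebra on these symbols. It acts on cohomology, and it acts on each $\mathbf S(r)$ through the model operators of $\sigma_Q$.

Put $r_0=(\rho_\tau\oplus\rho_\tau(-1))_\tau$. Then
\[
\mathbf S(r_0)=\bigoplus_{\mathbf j}\mathbf S_{\mathbf j},\qquad\mathbf S_{\mathbf j}=\bigotimes_\tau\textstyle\bigwedge^{n-j_\tau}\rho_\tau\otimes\bigwedge^{j_\tau}(\rho_\tau(-1)).
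\]
The representations $\rho_\tau$ and $\rho_\tau(-1)$ of $\Gamma$ are irreducible and distinct. So $r_{0,\tau}(\Gamma)$ spans $\mathfrak{gl}_n\oplus\mathfrak{gl}_n$. Hence the $\mathbf S_{\mathbf j}$ are simple, pairwise non-isomorphic $\mathcal F$-modules.

\begin{prop}\label{p:const}
Let $\mathsf S$ be a simple $\mathcal F$-subquotient of $H^*(X,\cV)_\fm$ that contains a Galois eigenvector of weight at most $2$. Then $\mathsf S$ is one of the $\mathbf S_{\mathbf j}$.
\end{prop}

\begin{proof}
The Galois action on $\mathsf S$ is determined by the $\Phi_Q$. By Lemma \ref{l:wt}, $\mathsf S$ does not occur in odd degree. So it has non-zero multiplicity in $\sum_i(-1)^i[H^i(X,\cV)_\fm]$.

Let $x\in\mathcal F$, and put $e=\binom{2n}{n}^d$. The coefficients of the characteristic polynomial of $x$ on $\mathbf S(r)$ are invariant polynomials in finitely many matrices $r_\tau(\sigma)$. By \cite{Pr}, they are polynomials in traces of products of these matrices. So they are given by polynomials $b_1,\dots,b_e$ in the symbols $T_{Q,\tau}$, independently of $r$. By the Cayley--Hamilton theorem,
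\[
y=x^e+b_1x^{e-1}+\dots+b_e
\]
kills every $\mathbf S(r)$.

Let $w$ be the product of an element of $\mathcal F$ and a Hecke operator outside $S$. By Lemma \ref{l:gen}, $\operatorname{str}(yw)=0$ in each weight $\mu_m$. By Lemma \ref{l:cont}, the same holds in weight $\mu$. Choose the Hecke operator to be the projector onto the $\fm$-part. The density theorem then shows that $y$ kills every simple module of non-zero multiplicity. In particular it kills $\mathsf S$.

The symbols $T_{Q,\tau}$ act by the same scalars on $\mathsf S$ and on $\mathbf S(r_0)$. So if $x$ kills $\mathbf S(r_0)$, then $x^e$ kills $\mathsf S$. The annihilator of $\mathbf S(r_0)$ thus acts on $\mathsf S$ as a nil ideal, hence as zero. Therefore $\mathsf S$ is a constituent of $\mathbf S(r_0)$.
\end{proof}

We will use the following remark twice. The Lie algebra of the image of $\rho_\tau\oplus\epsilon$ is reductive, and $\epsilon$ is non-zero on its centre. By strong irreducibility, this gives:
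\begin{itemize}
\item[$(*)$] every open subgroup of $\Gamma$ contains an element on which $\rho_\tau$ is scalar and $\epsilon$ has infinite order.
\end{itemize}

\begin{thm}\label{t:iota}
There is a $G_{F_0}$-isomorphism $\iota:\ad\rho_\tau\to W_\tau\otimes E_\lambda$ with $\iota(1)=L_\tau\xi$, such that for every good sequence $Q$,
\begin{equation}\label{e:iota}
\bigl(A_{Q,\tau}-\tr\rho_\tau(\sigma_Q)\bigr)L_\tau\xi=\bigl(\epsilon(\sigma_Q)^{-1}-1\bigr)\,\iota(\rho_\tau(\sigma_Q)).
\end{equation}
Put $b=\frac1n\langle L_\tau\xi,L_\tau\xi\rangle_\tau\in E^\times$. Then
\begin{equation}\label{e:isom}
\langle\iota h,\iota g\rangle_\tau=\frac{b}{n-1}\bigl(\tr h\,\tr g-\tr(hg)\bigr).
\end{equation}
\end{thm}

\begin{proof}
Write $g=\rho_\tau(\sigma_Q)$, $t=\epsilon(\sigma_Q)^{-1}$ and $B=A_{Q,\tau}-\tr g$. Suppose that a non-zero vector in $\mathbf S_{\mathbf j}$ is killed by all these $B$. Then $\mathfrak{gl}_n\oplus\mathfrak{gl}_n$ acts on it through the character $(\tr,0)$, so $j_\tau=0$.

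By Corollary \ref{c:B} and Proposition \ref{p:const}, the line spanned by $\xi$ is therefore $\mathbf S_{\mathbf 0}$. Since $\xi$ is Galois-invariant, Proposition \ref{p:cong} shows that $\Phi_Q$ acts on $H^*(X,\cV)$ as $\prod_{\tau'}\det\rho_{\tau'}(\sigma_Q)\cdot\sigma_Q$.

Choose a composition series of the $\mathcal F$-module $W\otimes E_\lambda$. Consider the graded piece in which $L_\tau\xi$ first appears. It is some $\mathbf S_{\mathbf j}$, by Proposition \ref{p:const}. By Lemma \ref{l:comm}, $j_{\tau'}=0$ for $\tau'\ne\tau$. As $L_\tau\xi\in W$ is Galois-invariant, the character $\epsilon^{j_\tau-1}$ occurs in $\End(\bigwedge^{j_\tau}\rho_\tau)$. So $j_\tau=1$, by $(*)$.

The graded piece is thus $\ad\rho_\tau$, and $B$ acts on it by $h\mapsto tgh-hg$. The image of $L_\tau\xi$ is invariant, hence scalar. We normalize it to be $1$.

The vectors $BL_\tau\xi$ lie in $W_\tau$, by Corollary \ref{c:B}. Their images $(t-1)g$ span $\ad\rho_\tau$. Since $\dim W_\tau=n^2$, these vectors span $W_\tau\otimes E_\lambda$, which maps isomorphically onto the graded piece. Let $\iota$ be the inverse map. It satisfies \eqref{e:iota}. Replacing $Q$ by $\gamma Q$ in \eqref{e:iota} shows that $\iota$ is $G_{F_0}$-equivariant.

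As $\tau$ varies, these $d$ graded pieces are distinct and exhaust $W$. So each step of the series is a sum of spaces $W_{\tau'}$. Hence $B\iota(h)\equiv\iota(tgh-hg)$ modulo the radical of $\langle\ ,\ \rangle_\tau$. Also $\langle\iota h,\iota1\rangle_\tau=b\tr h$, since this functional is Galois-invariant. By Lemma \ref{l:comm}, the adjoint of $B$ for $\beta$ is $(t-1)\tr g-B$. Now \eqref{e:BL} with $k=n-1$ gives
\begin{align*}
(n-1)(t-1)\langle\iota h,\iota g\rangle_\tau&=\beta(\iota h,\,BL_\tau^{n-1}\Omega_\tau\xi)\\
&=\bigl\langle((t-1)\tr g-B)\iota h,\ \iota1\bigr\rangle_\tau\\
&=b\,(t-1)\bigl(\tr g\,\tr h-\tr(gh)\bigr).
\end{align*}
The matrices $g$ with $t\ne1$ span $\ad\rho_\tau$, so \eqref{e:isom} follows.
\end{proof}

\section{Derived Hecke action and motivic cohomology}\label{s:B}

In this section $\tau=\tau_0$, and $\mathsf M=W_\tau^\vee$. The dual of $\iota$ identifies $\mathsf M_\lambda$ with $\ad\rho$.

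\subsection{The reciprocity law}

By Lemma \ref{l:wt}, $H^{2q_0+1}(X,\cV)_\fm=0$. So there is an exact sequence
\begin{equation}\label{e:ext}
0\to(I_f^-)^K\otimes\sH^{q_0+1}(1)\xrightarrow{\ \delta\ }H^{2q_0+2}(X,\partial;\cV)_\fm(1)\to H^{2q_0+2}(X,\cV)_\fm(1),
\end{equation}
and the image of the last map contains $W$. Pull it back to $W_\tau$. Then push it out along an $E$-linear functional on $(I_f^-)^K$ that sends $u$ to $1$. We obtain an extension of $G_{F_0}$-modules
\[
0\to\sH^{q_0+1}\otimes E_\lambda(1)\to\widetilde W\to W_\tau\otimes E_\lambda\to0 .
\]
Choose a linear section $f$, and let $c(\gamma)=\gamma f\gamma^{-1}-f$ be the associated cocycle. Write $c=\sum_jc_j\otimes v_jh_0$. This defines classes $c_j\in H^1(F_0,\ad\rho(1))$.

\begin{prop}\label{p:rec}
After possibly changing the sign of $c$, Theorem B(2) holds for these classes.
\end{prop}

\begin{proof}
For $\fQ$ above a prime $q$ split in $F'$, put $B_\fQ=A_{\fQ,\tau}-\tr\rho(\Fr_\fQ)$, and
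\[
\theta_\fQ=(q-1)^{-1}B_\fQ L_\tau\xi\in W_\tau\otimes E_\lambda .
\]
Fix a lattice $W^\circ$ in this space. For each $k\ge0$ there is $m(k)$ such that
\[
(q-1)\bigl(\theta_\fQ-\iota\rho(\Fr_\fQ)\bigr)\in p^{2k}W^\circ\qquad\text{for all }\fQ\text{ above }\mathcal P_{m(k)} .
\]
Otherwise we could choose a good sequence violating \eqref{e:iota}.

Let $\mathcal P$ be the set of $q$ that lie in $\mathcal P_{m(k)}$ for $k=\operatorname{ord}_p(q-1)$. It has density one among the split primes, since the density of the primes with $\operatorname{ord}_p(q-1)>k$ tends to zero. Along a Taylor--Wiles sequence $Q$ above $\mathcal P$, we have $\theta_\fQ\to\iota\rho(\sigma_Q)$.

Consider the relative class $B_\fQ(\widetilde L\cup\xi)$. Its image in the cohomology of $X$ is $2(q-1)\theta_\fQ$, because $B_\fQ$ kills $L_{\tau'}\xi$ for $\tau'\ne\tau$. So it defines an element
\[
y_\fQ=2(q-1)f(\theta_\fQ)+x_\fQ\in\widetilde W,\qquad x_\fQ\in\sH^{q_0+1}\otimes E_\lambda(1).
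\]
Both $y_\fQ$ and $\theta_\fQ$ are fixed by $\Fr_\fQ$, which acts on $x_\fQ$ by $q^{-1}$. Therefore
\[
2(q-1)\,c(\Fr_\fQ)\theta_\fQ+(q^{-1}-1)x_\fQ=0,\qquad\text{that is,}\qquad x_\fQ=2q\,c(\Fr_\fQ)\theta_\fQ .
\]
Along $Q$, the classes $y_\fQ$ thus tend to
\[
2\,c(\sigma_Q)\bigl(\iota\rho(\sigma_Q)\bigr)=2\sum_j\tr\bigl(\rho(\sigma_Q)c_j(\sigma_Q)\bigr)\,v_jh_0 .
\]

On the other hand, $B_\fQ\xi=0$, so $B_\fQ(\widetilde L\cup\xi)$ is the commutator of Proposition \ref{p:key} applied to $\xi$. By that proposition and Lemma \ref{l:bdy}, the classes $y_\fQ$ tend to $\pm2\,T'_Qh_0$, with a sign independent of $Q$. We absorb this sign into $c$.

The two sides of \eqref{e:main} now agree on $h_0$. By Theorem A, both lie in $\sV\otimes E_\lambda(1)$, where an element is determined by its value on $h_0$.
\end{proof}

\begin{lem}\label{l:uniq}
Let $F\subset F_1\subset F'$, and let $c\in H^1(F_1,\ad\rho(1))$. If $[\sigma](c)=0$ for all $\sigma$ in a non-empty open subset of $G_{F'(\mu_{p^\infty})}$, then $c=0$.
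\end{lem}

\begin{proof}
The subset contains a coset of $\Gamma_1\cap\ker\epsilon$, for a small open normal subgroup $\Gamma_1\subset\Gamma$. By strong irreducibility, $\rho$ is irreducible on the commutator subgroup of $\Gamma_1$. So the matrices $\rho(\sigma)$, for $\sigma$ in the coset, span $\ad\rho$.

Let $\gamma\in\Gamma_1\cap\ker(\rho\oplus\epsilon)$. Comparing $[\gamma\sigma](c)$ with $[\sigma](c)$ gives $\tr(\rho(\sigma)c(\gamma))=0$ on the coset. Hence $c(\gamma)=0$. So $c|_{\Gamma_1}$ is inflated from the image of $\rho\oplus\epsilon$. By $(*)$, this image has a central element acting on $\ad\rho(1)$ by a scalar other than $1$. Thus $c|_{\Gamma_1}=0$, and so $c=0$.
\end{proof}

By Chebotarev's theorem, every element of $G_{F'(\mu_{p^\infty})}$ equals $\sigma_Q$ for a Taylor--Wiles sequence $Q$ above $\mathcal P$. For $\gamma\in G_F$, the definitions give $T'_{\gamma Q}=\epsilon(\gamma)T'_Q$ and $\sigma_{\gamma Q}=\gamma\sigma_Q\gamma^{-1}$. So the conjugates of the $c_j$ by $\gamma$ also satisfy \eqref{e:main}. By Lemma \ref{l:uniq}, each $c_j$ is invariant under $\mathrm{Gal}(F_0/F)$. It therefore descends uniquely to $F$.

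\subsection{The motivic classes}

Let $Z$ be a smooth projective toroidal compactification of the Kuga--Sato variety $Z^\circ$ \cite{La2}. Let $D\subset Z$ be the preimage of the zero-dimensional cusps of $X^*$. For a fine enough cone decomposition, the components of $D$ and the connected components of their intersections are smooth projective toric varieties. Enlarge $F_0$ so that they are all defined and split over it. Let $D^{(i)}$ be the disjoint union of the $(i+1)$-fold intersections of components.

\begin{prop}\label{p:mot}
The motive $\mathsf M$ is a quotient of some $h^{2s}(Z)(s)$. There are classes $z_j\in CH^{s+1}(Z,1)\otimes E$, independent of $\lambda$, whose regulators in $H^1(F_0,\mathsf M_\lambda(1))$ are the $c_j$. Also $L_\tau\xi$ defines a morphism of motives $E\to W_\tau$.
\end{prop}

\begin{proof}
The motive $W_\tau$ has weight zero. It lies in the interior part of $H^{2k}(Z^\circ)(k)$ for some $k$. By semisimplicity, we may lift it to a submotive of the image of $H_c^{2k}(Z^\circ)(k)$ in $H^{2k}(Z)(k)$. The lift restricts to zero on $D$. Dually, $\mathsf M$ is a quotient of $h^{2s}(Z)(s)$, where $s=\dim Z-k$.

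The cohomology of $D$ has only even weights, so the sequence
\[
0\to H^{2k-1}(D)(k)\to H^{2k}(Z,D)(k)\to H^{2k}(Z)(k)
\]
is exact. It maps to \eqref{e:ext}, by restriction followed by projection to $\cV$ and to the $\fm$-part. So $c_j$ is obtained from it by pulling back to $W_\tau$ and pushing out along a map
\[
\phi_j:H^{2k-1}(D)\to E(1-k).
\]
This map is defined in Betti cohomology over $E$, and it is Galois-equivariant.

By weights, $\phi_j$ factors through the top graded piece $\mathrm{gr}^W_{2k-2}H^{2k-1}(D)$. This piece is $H^1$ of the complex $H^{2k-2}(D^{(\bullet)})$. Chow groups and homology agree for smooth projective toric varieties. So $\phi_j$ is an element of $H_1$ of the complex $CH_{k-1}(D^{(\bullet)})\otimes E$.

That group is the term $E^2_{1,0}$ of the Mayer--Vietoris spectral sequence
\[
E^1_{i,l}=CH_{k-1}(D^{(i)},l)\otimes E\ \Longrightarrow\ CH_{k-1}(D,i+l)\otimes E .
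\]
No further differential enters or leaves this term. Hence $\phi_j$ is the homology class of an element of $CH_{k-1}(D,1)\otimes E$. Let $z_j$ be its image in $CH_{k-1}(Z,1)\otimes E=CH^{s+1}(Z,1)\otimes E$. The regulator of a higher cycle supported on $D$ is, up to a universal sign, the push-out of $H^{2k}(Z,D)$ along its homology class \cite[\S9]{Ja}. After adjusting the sign, $z_j$ has regulator $c_j$.

Finally, $\xi$ has the lowest possible weight, so it comes from $Z$. Its line is cut out by a Hecke operator, so it is a motive. Lift this motive to $H^*(Z)$. The lift is non-zero on $D$, since $\xi|_\partial\ne0$. By purity, it is non-zero on a component of $D$, whose motive is a sum of Tate motives. So $E\xi$ is the unit motive, which gives the last claim.
\end{proof}

\begin{proof}[Proof of Theorem B]
By \eqref{e:isom}, the trace form corresponds under $\iota$ to
\[
(x,y)\longmapsto b^{-2}\langle x,L_\tau\xi\rangle_\tau\langle y,L_\tau\xi\rangle_\tau-(n-1)b^{-1}\langle x,y\rangle_\tau .
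\]
This is a non-degenerate pairing of motives on $W_\tau$, independent of $\lambda$. Give $\mathsf M$ the dual pairing. The theorem now follows from Propositions \ref{p:rec} and \ref{p:mot}, together with the descent of the $c_j$ to $F$.
\end{proof}

\begin{proof}[Proof of Corollary C]
By \eqref{e:main}, the span of the $c_j$ carries the Selmer action $\phi\mapsto\sum_j\phi(c_j)v_j$.

Any Selmer action is an element $c'\in\mathcal S\otimes\End(\sH)$. The functionals $[\sigma]$ kill $c'-\sum_jc_j\otimes v_j$ for all $\sigma$ in a non-empty open set. By Lemma \ref{l:uniq}, $c'=\sum_jc_j\otimes v_j$. The $v_j$ are linearly independent, so each $c_j$ lies in $\mathcal S$. If $\phi(c_j)\in E$ for all $j$, then $\phi$ acts by an element of $\sV$, which preserves $\sH$. If the cohomology is free of rank one, then $\mathcal S^\vee\to\sV\otimes E_\lambda$ is bijective, so the $c_j$ form a basis of $\mathcal S$.
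\end{proof}

\subsection{Comparison with Venkatesh's formulation}\label{s:comp}

In \cite[\S1.5]{Ve}, a derived Hecke operator at $\fq$ is matched with a functional on the Selmer group. The functional is the local Tate pairing against the product of the residue symbol and $\rho(\Fr_\fq)$. For $\mathrm{PGL}_2$ one uses the trace-free matrix $2\rho(\Fr_\fq)-\tr\rho(\Fr_\fq)$ instead. On an unramified class $c$, this pairing is $\tr(\rho(\Fr_\fq)c(\Fr_\fq))$, up to the sign convention for local duality. So its limit along $Q$ is $[\sigma_Q]$.

Venkatesh imposes the matching at primes where $\bar\rho(\Fr_\fq)$ has distinct eigenvalues in the residue field. This is an open condition on $\sigma_Q$. The resulting subset of $G_{F'(\mu_{p^\infty})}$ is non-empty when $\bar\rho(G_F)\supset\mathrm{SL}_n(\mathbb F_p)$ and $p>\max(2n,[F_0:F])$. Indeed, $F'/F$ is then Galois of degree prime to $p$, and $\mathrm{SL}_n(\mathbb F_p)$ is perfect and generated by elements of order $p$. So in the large image setting of \cite{Ve}, an action defined by his reciprocity law is a Selmer action, and Corollary C gives the conjectured rationality.

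\end{document}
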